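\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\T}{^{\top}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title[The phase transition of low-rank and sparse separation]{The phase transition of low-rank and sparse signal separation and applications to matrix completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

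\begin{abstract}
We study the reconstruction of a low-rank matrix $L_0$ from a random subset of the entries of $L_0+S_0$, where $S_0$ is sparse, by the convex program of robust principal component analysis. The rank is proportional to the dimensions, and fixed fractions of the entries are corrupted or missing. The singular vectors of $L_0$ are uniformly distributed, and the positions and signs of the errors are random. The main result gives, for every weight in the program, an explicit number $\Theta$ such that, with probability tending to one, the reconstruction is exact and stable if $\Theta>0$ and fails if $\Theta<0$.

As applications, we show that nuclear norm matrix completion has the same phase transition as recovery from Gaussian measurements, and that robust principal component analysis with the best weight succeeds up to the point where the statistical dimensions of the two components fill the space.
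\end{abstract}
\maketitle

\section{Introduction}

Splitting a measured signal into components of different nature is a basic step in many imaging procedures. In morphological component analysis \cite{starck}, each component is sparse in its own dictionary. Motivated by hybrid imaging, where the same medium is probed several times, Alberti and Ammari \cite{aa} considered measurements $h_i=f+g_i$, $i=1,\dots,N$. They proved that these can be separated stably when the representations of the $g_i$'s are sufficiently disjoint. Their theorem concerns an $\ell^0$ minimization under a hypothesis that is hard to verify, and they left its convex counterpart open. They also observed that the coefficients of the $h_i$'s form the sum of a low-rank matrix and a sparse matrix, and asked whether robust principal component analysis (rPCA) can be applied. Behind both questions lies a quantitative one: how large can the shared part and the varying part of the measurements be before convex separation breaks down?

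In rPCA \cite{clmw,cspw}, one minimizes a weighted sum of the nuclear norm of one component and the $\ell^1$ norm of the other. When entries are missing rather than corrupted, this becomes nuclear norm matrix completion \cite{cr}. For incoherent $n\times n$ matrices with a constant fraction of random errors or missing entries, exact recovery is known when the rank is at most $n$ divided by a power of $\log n$ \cite{clmw,ct,gross,recht,li,cjsc,dingchen}. The experiments in \cite{cr,clmw} indicate much more: recovery persists at ranks proportional to $n$, and stops along a sharp curve.

Such curves have been computed for models with far more randomness. These include Gaussian measurements of a low-rank matrix \cite{dgm,almt}, measurement maps with independent entries \cite{ot}, and separation problems in which one component undergoes a uniformly random rotation of the whole space of matrices \cite{mt,almt}. Those models involve about $n^4$ random parameters. In rPCA and matrix completion the relative position of the two structures is fixed by the singular vectors alone, that is, by about $n^2$ parameters. To our knowledge, neither the curve nor exact recovery at any rank proportional to $n$ has been established for these two problems. For sparse vectors and structured sensing matrices, see \cite{dsl} for the universality of estimation errors and \cite{czjdl} for exact recovery at a small linear sparsity.

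In this paper we determine the phase transition of rPCA with missing entries, for every weight and every aspect ratio, when the singular vectors are uniformly distributed (Theorem~\ref{thm:main}). For instance, a square matrix of rank $n/10$ can be completed from any fraction of its entries above approximately $35.1\%$, and not from a smaller one. If all entries are observed and the weight is well chosen, it can be recovered with up to about $30\%$ of them corrupted.

The proof constructs a dual certificate in two stages. An approximate certificate is obtained by alternating an entrywise and a spectral nonlinearity. The iteration is of the orthogonal message passing type \cite{maping,vamp}, which was used for compressed rPCA in \cite{xyy}; the idea of producing certificates by message passing is due to \cite{blm}. Rigorous analyses are available when the nonlinearities are coupled through a random or delocalized matrix \cite{bmn,dls,dsl,gjkp}. Here they act directly on the same matrix. We show that their derivatives are nevertheless asymptotically free, and conclude by Gaussian integration by parts, as in \cite{chatterjee}. The second stage removes the remaining error exactly, by repeated truncation of entries and singular values. It is related to the truncation algorithm of \cite{lv} and to the golfing scheme of \cite{gross}, but it requires no fresh samples and so loses nothing in the threshold.

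The paper is organized in the following way. Section~\ref{sec:rpca} recalls the convex program and some standard tools. The main result is stated and proved in Section~\ref{sec:main}. Section~\ref{sec:appl} contains the applications to matrix completion and signal separation, and Section~\ref{sec:concl} some final comments. The two propositions on which the construction rests are proved in Appendix~\ref{sec:app}.

\section{Low-rank matrices and robust principal component analysis}\label{sec:rpca}

\subsection{Introduction to rPCA}

We work in $\R^{n\times N}$, set $d=nN$, and denote the position of an entry by $\alpha$. The operator, Frobenius and nuclear norms are $\norm{\cdot}$, $\norm{\cdot}_F$ and $\norm{\cdot}_*$, while $\norm{\cdot}_1$, $\norm{\cdot}_4$ and $\norm{\cdot}_\infty$ are entrywise norms. The letters $C$ and $c$ denote positive constants independent of $n$.

Let $L_0=U\Sigma V\T$ have rank $r$, with $U\T U=V\T V=I_r$, and suppose that $M=L_0+S_0$ is known on a set $\Omega$ of positions. The reconstruction consists in minimizing
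\begin{equation}\label{eq:program}
J(L)=\sqrt n\,\norm{L}_*+\lambda\sum_{\alpha\in\Omega}|M_\alpha-L_\alpha| .
\end{equation}
The weight proposed in \cite{clmw} corresponds to $\lambda=1$. The value $\lambda=\infty$ stands for the constraint $L=M$ on $\Omega$, namely for matrix completion.

For $\theta\in(0,1]$ define
\[
K_L^\theta=\sqrt n\,\{UV\T+W:\ U\T W=0,\ WV=0,\ \norm W\le\theta\},\qquad
K_S=\prod_\alpha[a_\alpha-b_\alpha,a_\alpha+b_\alpha],
\]
where $(a_\alpha,b_\alpha)$ equals $(0,0)$ off $\Omega$, equals $(\lambda\operatorname{sign}(S_0)_\alpha,0)$ at the corrupted observed entries, and equals $(0,\lambda)$ at the clean ones. Up to a sign, $K_L=K_L^1$ and $K_S$ are the subdifferentials at $L_0$ of the two terms of $J$. Let $h_L$ and $h_S$ be their support functions, so that $h_S(Z)=\sum_\alpha(a_\alpha Z_\alpha+b_\alpha|Z_\alpha|)$ with $\infty\cdot0=0$. The derivative of $J$ at $L_0$ in the direction $-Z$ is
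\[
\Psi(Z)=h_S(Z)+h_L(-Z).
\]
Hence $J(L_0-Z)\ge J(L_0)+\Psi(Z)$ for every $Z$, and $L_0$ is not a minimizer if $\Psi(Z)<0$ for some $Z$.

\subsection{Spectral functions and Gaussian inequalities}

For an odd function $\chi$, we write $\chi[A]$ for the matrix obtained by applying $\chi$ to the singular values of $A$. If $\chi$ is $1$-Lipschitz, so is $A\mapsto\chi[A]$ in the Frobenius norm. Let $\clip_\theta$ be the projection of $\R$ onto $[-\theta,\theta]$. Then $\clip_\theta[\cdot]$ is the Euclidean projection onto $\{\norm A\le\theta\}$. We use the Marchenko--Pastur law, and the fact that the singular values of a standard Gaussian $n_1\times n_2$ matrix, $n_1\ge n_2$, lie within $\sqrt{n_2}+x$ of $\sqrt{n_1}$ with probability at least $1-2e^{-x^2/2}$ \cite{ds}.

Let $g,g'$ be independent standard Gaussian vectors. For a function $F(g)$, the derivative $\nabla F$ is regarded as an operator between Euclidean spaces. If $F$ takes values in a normed space, Pisier's inequality \cite{pisier} states that $\E\norm{F-\E F}^m\le(\pi/2)^m\,\E\norm{\nabla F(g)g'}^m$ for $m\ge1$. For scalar functions and for matrices of size $O(n)$, respectively, it gives
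\begin{equation}\label{eq:pisier}
\E|F-\E F|^m\le C_m\E\norm{\nabla F}^m,\qquad \E\norm{F-\E F}^m\le C_m n^{m/2}\,\E\norm{\nabla F}^m .
\end{equation}
For the second bound, note that a centered Gaussian matrix with covariance at most the identity is a conditional expectation of a standard one. Finally, if $\E F=0$ and $g_u=ug+\sqrt{1-u^2}\,g'$, Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\E\langle F',F\rangle=\int_0^1\E\tr\bigl(\nabla F'(g)\,\nabla F(g_u)\T\bigr)\,du
\end{equation}
for $C^1$ functions $F,F'$ with derivatives of polynomial growth; see \cite{chatterjee}.

\section{The phase transition for low-rank and sparse separation}\label{sec:main}

\subsection{Introduction and main assumptions}

We let $n\to\infty$ under the following assumptions.
\begin{description}
\item[A1] $N/n\to\gamma\in(0,1]$ and $r/n\to\rho\in(0,\gamma)$.
\item[A2] $U$ and $V$ are independent and uniformly distributed among the matrices with orthonormal columns. The positive singular values of $L_0$ are arbitrary.
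\item[A3] Independently of $U$, $V$ and of the other entries, each entry is observed with probability $\delta\in(0,1]$. An observed entry is corrupted with probability $p\in[0,1)$, by an error of uniformly random sign and arbitrary size.
\end{description}
The weight $\lambda\in(0,\infty]$ is fixed. When $\lambda=\infty$ we assume $p=0$ and $\delta<1$. The products of two independent Gaussian factors used in the experiments of \cite{cr,clmw} satisfy A2.

Throughout, $z$ is a standard Gaussian variable. Let
\[
d\mu_L(\sigma)=\frac{\sqrt{(\sigma_+^2-\sigma^2)(\sigma^2-\sigma_-^2)}}{\pi\gamma\sigma}\,\mathbf 1_{[\sigma_-,\sigma_+]}(\sigma)\,d\sigma,\qquad \sigma_\pm=\sqrt{1-\rho}\pm\sqrt{\gamma-\rho}.
\]
This is the limit of $N^{-1}\sum_i\delta_{\sigma_i}$, where the $\sqrt n\,\sigma_i$ are the singular values of a standard Gaussian $(n-r)\times(N-r)$ matrix. In particular, $\int\sigma^2d\mu_L=(1-\rho)(1-\rho/\gamma)<1$. Let $\mu_S$ be $\delta(1-p)$ times the law of $|z|$.

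\begin{defn}\label{def:theta}
For a measure $\mu$, a bound $\theta$ and $s\ge s_*\ge0$, set
\[
G(s;\mu,\theta,s_*)=\max\Bigl\{\Bigl(\int\sigma k\,d\mu\Bigr)^2:\ 0\le k(\sigma)\le\theta,\quad s_*+\int k^2d\mu\le s\Bigr\}.
\]
Let $G_L(s)=G(s;\mu_L,1,\rho/\gamma)$ and $G_S(s)=G(s;\mu_S,\lambda,\delta p\lambda^2)$. We define
\[
\Theta=\max_s\,\bigl(G_L(s)+G_S(s)-s\bigr),
\]
where $s$ ranges over the common domain of $G_L$ and $G_S$.
\end{defn}

The maximizers defining $G$ have the form $k=\min(t\sigma,\theta)$, so $\Theta$ is computed from one-dimensional integrals. Geometrically, $G(s)/s$ is the largest squared correlation of a Gaussian matrix with an element of squared norm $sd$ of the corresponding set, $K_L$ or $K_S$.

\subsection{Main result}

\begin{thm}\label{thm:main}
Assume A1--A3.
\begin{enumerate}
\item If $\Theta>0$, there is $c>0$ such that, with probability tending to one,
\begin{equation}\label{eq:margin}
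\Psi(Z)\ge c\norm Z_1\qquad\text{for every }Z\in\R^{n\times N}.
\end{equation}
On this event $L_0$ is the unique minimizer of \eqref{eq:program}. If $\lambda<\infty$ and $M$ is replaced by $M+E$ for an arbitrary $E$, every minimizer $L$ satisfies
\[
\norm{L-L_0}_1\le\frac{2\lambda}{c}\sum_{\alpha\in\Omega}|E_\alpha|.
\]
\item If $\Theta<0$, then with probability tending to one $L_0$ is not a minimizer of \eqref{eq:program}.
\end{enumerate}
\end{thm}

\begin{rem}
The case $\Theta=0$ occurs for at most one value of $p$ when the other parameters are fixed. Indeed, if $p$ decreases we may use the value $\lambda$ for $k$ on the entries that have become clean. This preserves the norm constraint and strictly increases $G_S$.
\end{rem}

The proof occupies the rest of this section. We shall need to perturb the sets $K_S$ and $K_L$, and so we first enlarge the class of models.

\subsection{The scalar parameters}

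A pair of functions $(a,b)$ of a standard Gaussian variable is called \emph{admissible} if the following holds: both have finitely many discontinuities; $a$ is odd and bounded; $b$ is even, with values in $[0,R]\cup\{\infty\}$ for some $R$; and $\P(b>0)>0$, $\P(b<\infty)>0$. The pairs $(a_\alpha,b_\alpha)$ given by A3 are independent copies of an admissible pair. For a general admissible pair, independent of $z$, and $\theta\in(0,1]$, set
\[
G_S(s)=\max\{(\E zk)^2:\ |k-a|\le b,\ \E k^2\le s\},\qquad G_L(s)=G(s;\mu_L,\theta,\rho/\gamma),
\]
where $k$ ranges over random variables, and define $\Theta(a,b,\theta)$ as before. This extends Definition~\ref{def:theta}. For $t\ge0$ let $k_t=a+\clip_b(tz-a)$ and
\begin{align*}
Q_S(t)&=\E k_t^2,& B_S(t)&=\E zk_t,\\
Q_L(t)&=\frac\rho\gamma+\int\min(t\sigma,\theta)^2d\mu_L,& B_L(t)&=\int\sigma\min(t\sigma,\theta)\,d\mu_L .
\end{align*}
For either index put $P(t)=B(t)/t$, $t>0$. We have $P_S=\P(|tz-a|<b)<1$ and $P_L\le\int\sigma^2d\mu_L<1$.

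\begin{lem}\label{lem:scalar}
Let $(a,b)$ be admissible and $\Theta=\Theta(a,b,\theta)$.
\begin{enumerate}
\item The condition $\Theta>0$ persists under small changes of $\theta$, under $L^2$-small changes of $a$ and $b$, and under the replacement of $b$ by $\min(b,R')$ with $R'$ large.
\item If $\Theta\ge0$, there are $t_S,t_L,s>0$ such that
\[
Q_S(t_S)=Q_L(t_L)=s,\qquad B_S(t_S)^2+B_L(t_L)^2\ge s,\qquad P_S(t_S)+P_L(t_L)\ge1 .
\]
Both inequalities are strict if $\Theta>0$, and both are equalities if $\Theta=0$.
\item If $\Theta<0$, then $\Theta(a,b+c,\theta)=0$ for some $c>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part 1 follows by projecting the two maximizers onto the perturbed constraints and slightly increasing $s$.

For either index, the maximum defining $G$ is attained by weak compactness, and $\sqrt G$ is concave and continuous on $[Q(0),\infty)$. It vanishes at $Q(0)$, and $G(s)<s$ for $s>0$. Thus $\phi(s)=G_L(s)+G_S(s)-s$ is negative at the left endpoint of its domain. Moreover $\phi(s)\to-\infty$ as $s\to\infty$, because $G_L$ is bounded and $\sqrt{G_S(s)}\le\sqrt{s\,\P(b=\infty)}+C$.

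Suppose that $1/(2t)>0$ is a supergradient of $\sqrt G$ at $s$. Then the maximizer at $s$ saturates the norm constraint and maximizes $2t\,\E zk-\E k^2$, or its analogue for $\mu_L$. Hence it is $k_t$, respectively $\min(t\sigma,\theta)$, so that $Q(t)=s$ and $G(s)=B(t)^2$. Consequently, every positive number between the one-sided derivatives of $G$ at an interior point $s$ equals $P(t)$ for some $t$ with $Q(t)=s$. In particular it is less than $1$.

If $\Theta>0$, there is a point of differentiability of both $G$'s at which $\phi>0$ and $\phi'>0$. If $\Theta=0$, at a maximum point of $\phi$ we can choose numbers between the one-sided derivatives of $G_S$ and of $G_L$ whose sum is $1$. In both cases each of the two numbers is less than $1$, and therefore both are positive. This proves part 2.

As $c\to\infty$, the function $G_S$ associated with $(a,b+c)$ tends to $s$, so $\Theta(a,b+c,\theta)$ becomes positive. The set of $c\ge0$ where it is positive is open by part 1. The set where it is nonnegative is closed, by weak compactness of the maximizers, since $s$ stays bounded. The infimum of the first set is the value required in part 3.
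\end{proof}

\subsection{Approximate and exact certificates}\label{sub:cert}

Fix an admissible pair and $\theta$ with $\Theta\ge0$, and take the parameters of Lemma~\ref{lem:scalar} part 2. We omit the arguments $t_S,t_L$. Since $B_L^2<s$, we can choose $w\in(0,1]$ so that
\[
\beta_S=wB_S,\qquad\beta_L=B_L,\qquad\beta_S^2+\beta_L^2=s .
\]
If $\Theta=0$ then $w=1$.

We realize the model on a standard Gaussian vector $g=(Y^0,\omega',\omega'',H_1,H_2)$, where the first three matrices are $n\times N$, $H_1$ is $n\times r$ and $H_2$ is $N\times r$. Write $\omega=(\omega',\omega'')$, $H=(H_1,H_2)$, $a_\alpha=a(\omega'_\alpha)$ and $b_\alpha=b(\omega'_\alpha)$. With $\sigma_0=(\sqrt\gamma-\sqrt\rho)/2$, let
\[
U=\clip_1\Bigl[\frac{H_1}{\sigma_0\sqrt n}\Bigr],\quad V=\clip_1\Bigl[\frac{H_2}{\sigma_0\sqrt n}\Bigr],\quad\Pi=I-UU\T,\quad\Pi'=I-VV\T .
\]
These four matrices have norm at most $1$ and are $Cn^{-1/2}$-Lipschitz functions of $g$. On an event $\mathcal G$ with $\P(\mathcal G)\ge1-Ce^{-cn}$, the matrices $U,V$ coincide with the polar factors of $H_1,H_2$. We take these polar factors as the singular vectors of $L_0$, in agreement with A2.

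A pair $(O_1,O_2)$ of signed permutation matrices acts on $n\times N$ matrices by $Z\mapsto O_1ZO_2\T$, and on $H_i$ by $H_i\mapsto O_iH_i$. This action preserves the law of $g$. We call a function of $g$ \emph{equivariant} if it commutes with the action. An equivariant $n\times N$ matrix has mean zero and identically distributed entries.

Set $\overline X=\clip_{3\sqrt n}[X]$ and define
\begin{align*}
k_S(y,\omega)&=a+\clip_b\bigl(t_S(wy+\sqrt{1-w^2}\,\omega'')-a\bigr),\\
k_L(X)&=\sqrt n\,UV\T+\clip_{\theta\sqrt n}\bigl[t_L\Pi\overline X\Pi'\bigr],
\end{align*}
where $k_S$ acts entry by entry. Starting from $Y^0$, consider the equivariant iteration
\begin{equation}\label{eq:iteration}
X^j=\frac{k_S(Y^j,\omega)-\beta_SY^j}{\beta_L},\qquad Y^{j+1}=\frac{k_L(X^j)-\beta_LX^j}{\beta_S}.
\end{equation}
The matrices $y^j=k_S(Y^j,\omega)$ and $x^j=k_L(X^j)$ belong to $K_S$ and, on $\mathcal G$, to $K_L^\theta$. They satisfy
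\begin{equation}\label{eq:residual}
y^j=\beta_SY^j+\beta_LX^j,\qquad y^j-x^j=\beta_S(Y^j-Y^{j+1}).
\end{equation}
The next result shows that they are close to each other. It is proved in \S\ref{sub:app1}.

\begin{prop}\label{prop:se}
For every fixed $j$, the empirical distribution of $(Y^j_\alpha,Y^{j+1}_\alpha,\omega_\alpha)$ converges to the law of $(z,z',\omega_{11})$, in the sense that the expected square of the quadratic Wasserstein distance tends to zero. Here $z,z'$ are jointly Gaussian, with unit variances and correlation $q_j$, and are independent of $\omega_{11}$. Moreover, $\E\norm{X^j-\overline{X^j}}_F^2=o(d)$.

If $\Theta>0$, then $1-q_j\le\vartheta^j$ for some $\vartheta<1$. If $\Theta=0$ and $\P(0<b<\infty)>0$, then $q_j\to1$.
\end{prop}

A residual that is small on average may still have large entries and large singular values. The following result, proved in \S\ref{sub:app2}, disposes of both.

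\begin{prop}\label{prop:exact}
There are $c_0,C_0>0$, depending only on $\rho$ and $\gamma$, with the following property. Fix $\ell\ge1\ge\eta>0$, and for each $n$ let $F\in\R^{n\times N}$ be an equivariant $\ell$-Lipschitz function of $g$. If
\[
\limsup_{n\to\infty}\,(\ell/\eta)^4\bigl(\E(|F_{11}|/\eta-1/2)_+^2\bigr)^{1/2}<c_0,
\]
then with probability $1-O(n^{-3})$ we can write
\[
F=F_1+\Pi F_2\Pi',\qquad\norm{F_1}_\infty\le4\eta,\qquad\norm{F_2}\le C_0\eta\sqrt n .
\]
\end{prop}

The error $F_1$ does not vanish at the corrupted or missing entries, where $K_S$ leaves no room for it. We absorb it by comparison with a slightly harder model. Let $\mathcal Z=\{Z:\norm Z_1\le d\}$.

\begin{lem}\label{lem:comparison}
Let $(a,b)$ be admissible, with finitely many values and $|a|,b\le R$. For $\kappa\in(0,1)$ there is a bounded, Lipschitz, admissible pair $(\tilde a,\tilde b)$, at $L^2$ distance at most $CR\sqrt\kappa$ from $(a,b)$ under a suitable coupling, such that
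\[
\E\sup_{Z\in\mathcal Z}\bigl(h(Z)+\kappa(\E b)\norm Z_1-h_S(Z)\bigr)\le\E\sup_{Z\in\mathcal Z}\bigl(h(Z)-\tilde h_S(Z)\bigr)
\]
for every deterministic bounded function $h$ on $\mathcal Z$. Here $\tilde h_S$ is formed with independent copies of $(\tilde a,\tilde b)$.
\end{lem}

\begin{proof}
Put $\psi_\alpha(x)=a_\alpha x+b_\alpha|x|$. Since $\E\psi_\alpha(x)=(\E b)|x|$, we have
\[
\psi_\alpha(x)-\kappa(\E b)|x|=(1-\kappa)\psi_\alpha(x)+\kappa(\psi_\alpha-\E\psi_\alpha)(x).
\]
By Jensen's inequality, the expected supremum does not decrease if $\kappa$ is replaced in this expression by independent Bernoulli variables $\xi_\alpha$ of mean $\kappa$. By symmetrization, it does not decrease if, where $\xi_\alpha=1$, we then replace $\psi_\alpha-\E\psi_\alpha$ by $\epsilon_\alpha(\psi_\alpha-\psi_\alpha')$. Here the $\epsilon_\alpha$ are random signs and the $\psi'_\alpha$ are independent copies.

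The function $\varphi=\psi_\alpha-\psi'_\alpha$ is $3R$-Lipschitz. As in the contraction principle \cite{lt}, for every bounded $h$,
\begin{align*}
2\,\E_\epsilon\sup_Z\bigl(h(Z)-\epsilon\varphi(Z_\alpha)\bigr)&\le\sup_{Z,Z'}\bigl(h(Z)+h(Z')+3R|Z_\alpha-Z'_\alpha|\bigr)\\
&=2\,\E_\epsilon\sup_Z\bigl(h(Z)-3R\epsilon Z_\alpha\bigr).
\end{align*}
Applying this to one entry at a time gives the claimed inequality for the pair $(a',b')$ that equals $(a,b)$ with probability $1-\kappa$ and $(\pm3R,0)$ with probability $\kappa/2$ each.

Realize $a'$ and $b'$ as an odd and an even step function of a Gaussian variable. Choose a bounded, even, Lipschitz function $\chi\ge0$ that vanishes near the jumps, has conditional mean $1$ on each step, and satisfies $\norm{\chi-1}_{L^2}\le\kappa$. Set $(\tilde a,\tilde b)=(\chi a',\chi b')$. Its conditional expectation given the step is $(a',b')$, and a last use of Jensen's inequality completes the proof.
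\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part 1.} By Lemma~\ref{lem:scalar} part 1, it is enough to prove \eqref{eq:margin} for $\lambda<\infty$, because decreasing $b$ decreases $\Psi$. Choose $\kappa$ small and $\theta<1$ close to $1$ so that the pair of Lemma~\ref{lem:comparison} satisfies $\Theta(\tilde a,\tilde b,\theta)>0$. Run \eqref{eq:iteration} with this pair and this $\theta$. The maps $k_S$ and $k_L$ are Lipschitz in all their arguments, uniformly in $n$. For the dependence of $k_L$ on $H$, this follows from $\norm{\overline X}\le3\sqrt n$. Hence $F=y^j-x^j$ is an equivariant $C^{j+1}$-Lipschitz function of $g$, with $C$ independent of $j$.

Fix $\eta\le\min(1,(1-\theta)/C_0)$. By \eqref{eq:residual} and Proposition~\ref{prop:se},
\[
\lim_{n\to\infty}\E(|F_{11}|/\eta-1/2)_+^2\le C\exp(-c\eta^2\vartheta^{-j})
\]
for large $j$. This bound is doubly exponential in $j$, whereas the Lipschitz constant grows only exponentially. We can therefore fix $j$ so that Proposition~\ref{prop:exact} applies. With probability $1-O(n^{-3})$ we obtain
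\[
y^j-F_1=x^j+\Pi F_2\Pi'\in K_L .
\]
On this event, for every $Z$,
\[
\tilde h_S(Z)+h_L(-Z)\ge\langle y^j,Z\rangle-\langle y^j-F_1,Z\rangle\ge-4\eta\norm Z_1 .
\]
The left-hand side is always at least $-C\sqrt n\norm Z_1$, and $\eta$ is arbitrarily small. Thus
\[
\E\sup_{Z\in\mathcal Z}\bigl(-\tilde h_S(Z)-h_L(-Z)\bigr)=o(d).
\]
Apply Lemma~\ref{lem:comparison} conditionally on the singular vectors, with $h(Z)=-h_L(-Z)$. The nonnegative variable $\sup_{\mathcal Z}(\kappa(\E b)\norm Z_1-\Psi(Z))$ has expectation $o(d)$. With probability tending to one it is at most $\kappa(\E b)d/2$, and \eqref{eq:margin} follows by homogeneity.

Uniqueness is immediate from \eqref{eq:margin}. Perturbing $M$ by $E$ changes $J$ by at most $\lambda\sum_\Omega|E_\alpha|$ at every point. Hence $c\norm{L-L_0}_1\le J(L)-J(L_0)\le2\lambda\sum_\Omega|E_\alpha|$.

\emph{Part 2.} By Lemma~\ref{lem:scalar} part 3, choose $c>0$ with $\Theta(a,b+c,1)=0$, and run \eqref{eq:iteration} with $(a,b+c)$ and $\theta=1$. Let $h_S^c$ be the support function of the enlarged box. Here $w=1$ and $P_S+P_L=1$. On $\mathcal G$, the matrices $y^j$ and $x^j$ are the projections of $t_SY^j$ and $t_L\overline{X^j}$ onto the enlarged box and onto $K_L$. Therefore
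\[
Z=P_S(t_SY^j-y^j),\qquad Z'=P_L(t_L\overline{X^j}-x^j)
\]
satisfy $h_S^c(Z)=\langle Z,y^j\rangle$ and $h_L(Z')=\langle Z',x^j\rangle$. By \eqref{eq:residual},
\[
Z+Z'=P_L(y^j-x^j)+\beta_L(\overline{X^j}-X^j).
\]
The elements of $K_L$ have Frobenius norm at most $\sqrt d$, and $h_S(Z)=h_S^c(Z)-c\norm Z_1$. It follows that
\[
\Psi(Z)\le\norm Z_F\norm{y^j-x^j}_F+2\sqrt d\,\norm{Z+Z'}_F-c\norm Z_1 .
\]
By Proposition~\ref{prop:se}, $\norm Z_F^2/d$ and $\norm Z_1/d$ converge in probability to constants independent of $j$. The second constant, $c_1$, is positive because $\P(b<\infty)>0$. Thus, with probability tending to one,
\[
\Psi(Z)/d\le C\sqrt{1-q_j}-cc_1/2 .
\]
This is negative for large $j$, and so $L_0$ is not a minimizer.
\end{proof}

\section{Applications to matrix completion and signal separation}\label{sec:appl}

Define
\begin{align*}
\Delta_L&=\min_{\tau\ge0}\Bigl\{\frac{\rho(1+\gamma-\rho+\tau^2)}{\gamma}+\int(\sigma-\tau)_+^2\,d\mu_L\Bigr\},\\
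\Delta_S&=\inf_{\tau\ge0}\bigl\{1-\delta(1-p)+\delta p\tau^2+\delta(1-p)\,\E(|z|-\tau)_+^2\bigr\}.
\end{align*}
These are the normalized statistical dimensions of the descent cones of the two norms \cite{almt}. For $\delta=1$, the function $\Delta_S$ describes the Donoho--Tanner curve. The identity $x^2/y=\max_\tau(2\tau x-\tau^2y)$ gives, for finite $\theta$,
\[
\sup_s\frac{G(s;\mu,\theta,s_*)}s=\sup_{\tau\ge0}\Bigl\{\int\sigma^2d\mu-\tau^2s_*-\int(\sigma-\tau\theta)_+^2d\mu\Bigr\}.
\]
Consequently,
\begin{equation}\label{eq:dim}
\max_sG_L(s)/s=1-\Delta_L,\qquad\sup_sG_S(s)/s=1-\Delta_S .
\end{equation}

\subsection{Matrix completion}

\begin{cor}\label{cor:mc}
Assume A1 and A2, and let each entry of $L_0$ be observed independently with probability $\delta<1$. If $\delta>\Delta_L$, then with probability tending to one $L_0$ is the unique matrix of least nuclear norm with the observed entries. If $\delta<\Delta_L$, then with probability tending to one it is not a minimizer.
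\end{cor}

\begin{proof}
For $\lambda=\infty$ and $p=0$ we have $G_S(s)=\delta s$. By \eqref{eq:dim}, $\Theta$ has the sign of $\delta-\Delta_L$.
\end{proof}

The number $\Delta_L$ is also the threshold for recovery from Gaussian measurements \cite{dgm,almt}. Thus, to leading order, an entry is worth as much to the nuclear norm method as a dense Gaussian measurement.

\subsection{Robust principal component analysis}

\begin{cor}\label{cor:rpca}
Assume A1--A3 with $p>0$. If $\Delta_L+\Delta_S<1$, there is a weight $\lambda$ for which the conclusions of Theorem~\ref{thm:main} part 1 hold. If $\Delta_L+\Delta_S>1$, the reconstruction fails with probability tending to one for every fixed $\lambda$.
\end{cor}

\begin{proof}
In the second case \eqref{eq:dim} gives $\Theta<0$. In the first, let $s_L$ maximize $G_L(s)/s$, and let $s_S$ maximize $G_S(s)/s$ for the weight $1$; it exists because $p>0$. For a general weight, $G_S(s)$ is replaced by $\lambda^2G_S(s/\lambda^2)$. With $\lambda=\sqrt{s_L/s_S}$ both ratios are maximal at $s_L$, whence $\Theta\ge(1-\Delta_L-\Delta_S)s_L>0$.
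\end{proof}

This is the condition obtained in \cite{almt} when one component is subjected to a uniformly random rotation of $\R^d$. The corollary shows that the rotation is not needed.

\begin{example}
Let $\gamma=1$ and $\rho=1/10$. Then $\Delta_L\approx0.351$, while the number of degrees of freedom of $L_0$ is about $0.19\,n^2$. For $\delta=1$, the equation $\Delta_L+\Delta_S=1$ gives $p\approx0.30$.
\end{example}

\subsection{Separation of multiple measurements}

Consider $N$ signals $h_i=f_i+A_gy_i\in\R^n$, where $A_g$ is an orthonormal basis, the $y_i$'s are sparse, and the $f_i$'s span an unknown subspace of dimension $r$. Then
\[
A_g\T[h_1\ \cdots\ h_N]=A_g\T[f_1\ \cdots\ f_N]+[y_1\ \cdots\ y_N].
\]
Assumption A2 is invariant under multiplication by $A_g\T$, and A3 is a probabilistic form of disjoint sparsity. Under these assumptions, Theorem~\ref{thm:main} says exactly when the components can be separated by \eqref{eq:program}, and no dictionary for the $f_i$'s is required.

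Part 1 of the theorem remains valid for all smaller ranks, because deleting corresponding columns of $U$ and $V$ enlarges $K_L$. When all the $f_i$'s coincide, as in \cite{aa}, the right singular vector is constant and A2 does not hold. That rank-one case falls within the scope of \cite{clmw}, under the incoherence and sparsity assumptions made there.

\section{Conclusions}\label{sec:concl}

We have determined the boundary between exact recovery and failure for rPCA and matrix completion when the rank is proportional to the dimensions. The threshold is explicit for every weight, and below it the reconstruction is stable under arbitrary perturbations of the data.

The proof gives no rate for the probabilities and no information on the critical window. It also uses the randomness of the singular vectors and of the signs of the errors. It would be interesting to identify the deterministic singular vectors for which the same threshold holds.

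\appendix

\section{Construction of the certificates}\label{sec:app}

\subsection{Proof of Proposition~\ref{prop:se}}\label{sub:app1}

In this subsection a random variable is $O(1)$ if each of its moments is bounded uniformly in $n$. It is $o(1)$ if, in addition, it tends to zero in probability. The symbols $O(x_n)$ and $o(x_n)$ are understood accordingly.

We consider linear operators $W$ on $\R^{n\times N}$, that is, $d\times d$ matrices $(W_{\alpha\beta})$, which are equivariant $C^1$ functions of two independent copies $(g,g')$. Put $\tau(W)=d^{-1}\E\tr W$. The operator $\E W$ commutes with all sign changes and permutations of rows and columns, so
\begin{equation}\label{eq:schur}
\E W=\tau(W)I .
\end{equation}
Denote the entrywise product by $\circ$. We use two classes of such operators:
\begin{itemize}
\item $\cD$ consists of the maps $Z\mapsto\varphi\circ Z$ with $\norm\varphi_\infty\le C$ and $\norm{\nabla\varphi}=O(1)$;
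\item $\cT$ consists of the sums of boundedly many maps $Z\mapsto AZA'$ and $Z\mapsto AZ\T A'$, where $A,A'$ have norm $O(1)$ and derivatives of norm $O(n^{-1/2})$.
\end{itemize}
Both are algebras, closed under transposition. Their elements are called letters, and a letter is \emph{centered} if its value under $\tau$ tends to zero. The next lemma says that the two algebras are asymptotically free. No independence between the letters is assumed.

\begin{lem}\label{lem:free}
If $W$ is a nonempty product of centered letters taken alternately from $\cD$ and $\cT$, then $\tau(W)\to0$.
\end{lem}

\begin{proof}
We show by induction on $j$ that
\begin{equation}\label{eq:flat}
\norm W_4^4=o(d)\qquad\text{for }W=T_0D_1T_1\cdots D_jT_j,
\end{equation}
where $T_i\in\cT$ and $D_i\in\cD$ are centered. By H\"older's inequality, \eqref{eq:flat} implies $\tr(DW)=o(d)$ for every bounded diagonal $D$. The lemma then follows from the cyclicity of the trace. Since $\norm W_4^4\le d\norm W^4=O(d)$, it suffices to prove \eqref{eq:flat} in expectation.

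By \eqref{eq:pisier} and \eqref{eq:schur},
\[
\E\norm W_4^4\le Cd\,\tau(W)^4+C\,\E\sum_{\alpha,\beta}\norm{\nabla W_{\alpha\beta}}^4 .
\]
We estimate the gradient one factor at a time. If the derivative falls on $D_i$, write $W=W_1D_iW_2$. The squared norm of the contribution is at most $O(1)\bigl((W_1\circ W_1)(W_2\circ W_2)\bigr)_{\alpha\beta}$, with an $O(1)$ factor independent of $\alpha,\beta$. Schur's test gives $\norm{W_2\circ W_2}\le\norm{W_2}^2$. The sum of the fourth powers is therefore $O(1)\norm{W_1}_4^4$, which is $o(d)$ by induction.

If the derivative falls on $A$ in a term $Z\mapsto AZA'$ of $T_i$, write $W=W_1T_iW_2$. Let $u_\alpha$ and $v_\beta$ be the rows of $W_1$ and the columns of $W_2$, viewed as $n\times N$ matrices. The squared norm of the contribution is at most $O(n^{-1})\norm{u_\alpha A'^{\top}v_\beta\T}_F^2$, which is $O(n^{-1})$ uniformly in $\alpha,\beta$. For a fixed matrix $E$, the map $v\mapsto Ev\T$ has squared Hilbert--Schmidt norm $n\norm E_F^2$. Hence $\sum_{\alpha,\beta}\norm{u_\alpha A'^{\top}v_\beta\T}_F^2=O(nd)$, and the sum of the fourth powers is $O(d/n)$. The derivative of $A'$ and the terms containing $Z\T$ are estimated in the same way.

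It remains to show that $\tau(W)\to0$. This is the hypothesis if $j=0$. Otherwise write $T_jT_0=T^\circ+cI$, with $\tau(T^\circ)=0$ and $c$ bounded. Then
\[
\tau(W)=\tau(D_1T_1\cdots D_jT^\circ)+c\,\tau(D_1T_1\cdots T_{j-1}D_j).
\]
Both terms tend to zero by the inductive hypothesis, except that for $j=1$ the second is $c\,\tau(D_1)$, which also tends to zero.
\end{proof}

\begin{lem}\label{lem:factor}
Let $\mathcal A$ be one of $\cD,\cT$ and let $\mathcal B$ be the other. Let $W_1,W_2$ be possibly empty products of centered letters, and let $E$ be a letter. Suppose that $W_1E$ and $W_2E$ are alternating and begin with a letter of $\mathcal B$. Then for every $A\in\mathcal A$,
\[
\tau(AW_1EW_2\T)-\tau(A)\,\tau(W_1EW_2\T)\to0 .
\]
\end{lem}

\begin{proof}
We may assume $\tau(A)=0$. The contribution of $E-\tau(E)I$ tends to zero by Lemma~\ref{lem:free}, so we are left with $\tau(AW_1W_2\T)$. If $W_1$ or $W_2$ is empty, Lemma~\ref{lem:free} applies again, after a transposition if necessary. Otherwise their last letters belong to the same algebra. Merge them into a new middle letter and argue by induction on the length.
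\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:se}]
Write \eqref{eq:iteration} as $X^j=f_S(Y^j,\omega)$ and $Y^{j+1}=f_L(X^j)$. Let $X$ be a standard Gaussian matrix independent of $H$. The choice of the parameters and the Marchenko--Pastur law give
\begin{equation}\label{eq:normalized}
\begin{gathered}
\E zf_S(z,\omega)=0,\qquad\E f_S(z,\omega)^2=1,\\
d^{-1}\E\langle X,f_L(X)\rangle\to0,\qquad d^{-1}\E\norm{f_L(X)}_F^2\to1 .
\end{gathered}
\end{equation}
For standard Gaussian inputs with correlation $q$, independent of $\omega$ and $H$, set
\[
\Phi_S(q)=\E f_S(z,\omega)f_S(z',\omega),\qquad\Phi_L(q)=\lim d^{-1}\E\langle f_L(X),f_L(X')\rangle .
\]
We shall prove the convergence with $q_0=0$ and $q_{j+1}=\Phi_L(\Phi_S(q_j))$.

\emph{Step 1: smooth nonlinearities.} Suppose first that \eqref{eq:normalized} holds for an odd function $f_S$ with bounded first and second derivatives, and for $f_L$ equal to $\sqrt n$ times a polynomial in $X/\sqrt n$, $H_1/\sqrt n$, $H_2/\sqrt n$ and their transposes. By induction and \eqref{eq:pisier}, all iterates have derivatives of norm $O(1)$, entries $O(1)$ and operator norm $O(\sqrt n)$. We have
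\begin{equation}\label{eq:chain}
\nabla X^j=D_j\nabla Y^j+R_j,\qquad\nabla Y^{j+1}=T_j\nabla X^j+R'_j,
\end{equation}
with $D_j\in\cD$ and $T_j\in\cT$. The operator $R_j$ acts only on the variables $\omega$, and $R'_j$ only on $H$. Moreover, $R_i(g)R_j(g_u)\T\in\cD$ and $R'_i(g)R'_j(g_u)\T\in\cT$.

We prove the following statements in the order $(\mathrm E_0),(\mathrm M_0),(\mathrm E_1),\dots$
\begin{description}
\item[$(\mathrm E_j)$] $(Y^0_{11},\dots,Y^j_{11},\omega_{11})$ converges in law to $(z^0,\dots,z^j,\omega_{11})$, where the $z^i$ are jointly Gaussian with unit variances and independent of $\omega_{11}$.
\item[$(\mathrm M_j)$] The expected normalized traces of monomials in $X^0,\dots,X^j,H_1,H_2$ and their transposes, each divided by $\sqrt n$, have the same limits as when the $X^i$ are jointly Gaussian matrices, independent of $H$, with independent positions and covariances $\E f_S(z^i,\omega)f_S(z^{i'},\omega)$.
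\end{description}
Statement $(\mathrm E_0)$ is clear. By \eqref{eq:normalized} and Gaussian integration by parts, $(\mathrm E_j)$ implies that $D_j$ is centered.

The trace of $Z\mapsto AZA'$ is $\tr A\tr A'$, and that of $Z\mapsto AZ\T A'$ is $O(n)$. For $A$ as in the definition of $\cT$, the variance of $n^{-1}\tr A$ is $O(n^{-2})$ by \eqref{eq:pisier}. Thus the limit of $\tau$ on the derivative of a polynomial is determined by the moments in $(\mathrm M_j)$. In particular, $(\mathrm M_j)$ and \eqref{eq:normalized} imply that $T_j$ is centered.

Assume the statements up to $(\mathrm E_j)$. Expanding \eqref{eq:chain}, and using that $Y^0$, $\omega$ and $H$ are distinct variables, we see that $\nabla X^{i'}(g)\nabla X^i(g_u)\T$, for $i,i'\le j$, is a sum of products $W_1EW_2\T$ as in Lemma~\ref{lem:factor} with $\mathcal B=\cD$. Let $F'$ be $\sqrt n$ times an $n\times N$ monomial, and let $\partial_{i'}F'\in\cT$ be its derivative with respect to $X^{i'}$. Apply \eqref{eq:ibp}, Lemma~\ref{lem:factor} and dominated convergence in $u$. Since $\int_0^1\tau(\nabla X^{i'}(g)\nabla X^i(g_u)\T)\,du=\E X^i_{11}X^{i'}_{11}$, we obtain
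\begin{equation}\label{eq:sd}
d^{-1}\E\langle X^i,F'\rangle=\sum_{i'}\E\bigl(X^i_{11}X^{i'}_{11}\bigr)\,\tau(\partial_{i'}F')+o(1).
\end{equation}
Here the derivative of $F'$ with respect to $H$ contributes terms $\tau(TW)$, where $T\in\cT$ and $W$ is an alternating product of centered letters that begins and ends in $\cD$. These tend to zero by Lemma~\ref{lem:free}, after splitting $T$ into a scalar and a centered part.

The trace of any monomial containing some $X^i$ is a multiple of an expression $\langle X^i,F'\rangle$. So \eqref{eq:sd} expresses each moment through moments of lower degree in the $X^i$'s. Gaussian matrices satisfy the same recursion, and the covariances converge by $(\mathrm E_j)$. This proves $(\mathrm M_j)$.

Assume now the statements up to $(\mathrm M_j)$. The covariances of $Y^1_{11},\dots,Y^{j+1}_{11}$ converge by $(\mathrm M_j)$, and the variances tend to $1$. Also $\E Y^0_{11}Y^{i+1}_{11}=\tau(T_iD_i\cdots T_0D_0)\to0$. The operators $\nabla Y^{i'}(g)\nabla Y^i(g_u)\T$ are sums of products as in Lemma~\ref{lem:factor}, this time with $\mathcal B=\cT$. Let $\psi$ be an odd function of $(y^0,\dots,y^{j+1},\omega)$, bounded with its first two derivatives. Applied entry by entry, it has partial derivatives in $\cD$. The argument for \eqref{eq:sd}, with the two algebras exchanged, gives
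\[
\E\,Y^i_{11}\psi=\sum_{i'}\E\bigl(Y^i_{11}Y^{i'}_{11}\bigr)\,\E\,\partial_{i'}\psi+o(1),
\]
where $\psi$ is evaluated at the position $(1,1)$. For even $\psi$ the two expectations containing $\psi$ vanish by symmetry. Taking trigonometric functions for $\psi$, we find that the characteristic function of any limit law solves the differential equation of a Gaussian vector independent of $\omega_{11}$. This proves $(\mathrm E_{j+1})$.

By \eqref{eq:pisier}, empirical averages of Lipschitz functions and empirical second moments have variance $O(1/d)$. Hence the empirical distributions converge as claimed, with the stated recursion for $q_j$.

\emph{Step 2: approximation.} Return to the actual nonlinearities and fix $\varepsilon>0$. Choose a smooth odd $\tilde f_S$ as in Step 1, within $\varepsilon$ of $f_S$ in the Gaussian $L^2$ norm. We claim that there is a polynomial map $\tilde f_L$ such that
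\begin{equation}\label{eq:approx}
\limsup d^{-1}\E\norm{f_L(X)-\tilde f_L(X)}_F^2\le\varepsilon^2
\end{equation}
whenever $\norm X=O(\sqrt n)$ and $X$ has the same limiting mixed moments with $H$ as an independent standard Gaussian matrix.

First, the limiting singular value distribution of $X/\sqrt n$ is supported in $[0,2]$ and all its moments converge, so $\E\norm{X-\overline X}_F^2=o(d)$. Second, $U$ and $V$ are approximated in operator norm by odd polynomials of $H_i/\sqrt n$, outside the exponentially unlikely event $\max_i\norm{H_i}>3\sqrt n$. After these replacements, which are allowed because spectral clipping is Lipschitz, it remains to approximate $\clip_\theta[A]$ for a polynomial expression $A$. The expected singular value distribution of $A$ converges, with all moments, to a compactly supported law that does not depend on $X$. Weierstrass' theorem on its support gives \eqref{eq:approx}.

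Subtracting small linear terms and rescaling, we arrange that $\tilde f_S,\tilde f_L$ satisfy \eqref{eq:normalized}, at the cost of replacing $\varepsilon$ by $C\varepsilon$. Let $\tilde X^j,\tilde Y^j$ be the corresponding iterates. The maps $f_S$ and $f_L$ are Lipschitz in $y$ and $X$, uniformly in $\omega$, $H$ and $n$. The function $f_S$ has linear growth and is continuous almost everywhere. Step 1 and \eqref{eq:approx} therefore give, by induction,
\[
\limsup d^{-1}\E\bigl(\norm{Y^j-\tilde Y^j}_F^2+\norm{X^j-\tilde X^j}_F^2\bigr)\le C_j\varepsilon^2 .
\]
As $\varepsilon\to0$, the correlation maps of $\tilde f_S,\tilde f_L$ converge uniformly. This shows that $\Phi_L$ exists and is continuous, and it proves the first two assertions of the proposition.

\emph{Step 3: convergence of the correlations.} For Gaussian $X$, the matrix $k_L(X)$ differs by $o(\sqrt d)$ in mean square from the projection $k$ of $t_LX$ onto $K_L^\theta$. Let $k'$ correspond to $X'$, which has correlation $q$ with $X$. Then
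\[
\norm{k-k'}_F^2\le t_L\langle k-k',X-X'\rangle,\qquad d^{-1}\E\langle k-k',X-X'\rangle\to2(1-q)\beta_L .
\]
Expand $\E\norm{k-k'-\beta_L(X-X')}_F^2$ and use $t_L=\beta_L/P_L$. The same calculation applies to $k_S$, with slope $wt_S=\beta_S/P_S$. We obtain
\[
1-\Phi_L(q)\le\frac{\beta_L^2}{\beta_S^2}\Bigl(\frac1{P_L}-1\Bigr)(1-q),\qquad1-\Phi_S(q)\le\frac{\beta_S^2}{\beta_L^2}\Bigl(\frac1{P_S}-1\Bigr)(1-q).
\]
Hence $1-q_{j+1}\le\vartheta(1-q_j)$ with $\vartheta=(1/P_S-1)(1/P_L-1)$. If $\Theta>0$, then $P_S+P_L>1$ and $\vartheta<1$.

If $\Theta=0$, then $\vartheta=1$ and $q_j$ is nondecreasing. When $\P(0<b<\infty)>0$, the inequality for $\Phi_S$ is strict for $|q|<1$. Indeed, with positive probability one input lies inside the interval and the other outside. By continuity, the limit of $q_j$ must be $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exact}}\label{sub:app2}

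Here all constants depend only on $\rho$, $\gamma$ and the order of the moments involved, and $n$ is large. Fix a smooth odd function $\chi$ with $\chi(x)=x$ on $[-1,1]$, $0\le\chi'\le1$ and $|\chi|\le2$, and put $\psi(x)=x-\chi(x)$. Let $\pi_0=(\E\Pi_{11})(\E\Pi'_{11})$, which tends to $(1-\rho)(1-\rho/\gamma)>0$.

Given $F$, $\ell$ and $\eta$, define
\[
E=\eta\,\psi(F/\eta),\qquad\widehat E=\eta\sqrt n\;\chi\Bigl[\frac E{\eta\sqrt n}\Bigr],\qquad F^+=E-\pi_0^{-1}\Pi\widehat E\Pi',
\]
where $\psi$ acts entry by entry. Then
\begin{equation}\label{eq:split}
F=(F-E)+\pi_0^{-1}\Pi\widehat E\Pi'+F^+,\qquad\norm{F-E}_\infty\le2\eta,\qquad\norm{\widehat E}\le2\eta\sqrt n .
\end{equation}
The matrix $F^+$ is equivariant and $C_1\ell$-Lipschitz, with $C_1\ge1$. The factor $\pi_0^{-1}$ is chosen so that $E_{ij}$ essentially cancels in $F^+_{ij}$. This is what makes the entries of $F^+$ small.

\begin{lem}\label{lem:step}
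Let $\ell\ge1\ge\eta$ and
\[
\varepsilon=\bigl(\E(|F_{11}|/\eta-1/2)_+^2\bigr)^{1/2}+\frac{\ell}{\eta\sqrt n}.
\]
If $\varepsilon\le1$, then $\norm{F^+_{ij}}_{L^{32}}\le C\ell\varepsilon^{1/2}$ for all $i,j$.
\end{lem}

\begin{proof}
Let $A=(|F|/\eta-1/2)_+$ and $A'=\psi'(F/\eta)$, entry by entry. Then $|E|\le\eta A$ and $0\le A'\le\min(1,2A)$. Put $u=\Pi e_i$ and $v=\Pi'e_j$, and denote Euclidean lengths by $|\cdot|$. For each fixed $m$ we claim that, in $L^m$,
\begin{equation}\label{eq:local}
|A\T e_i|+|Ae_j|\le C\varepsilon\sqrt n,\qquad\norm A_F\le C\varepsilon n,\qquad|E\T u|+|Ev|\le C\eta\varepsilon\sqrt n .
\end{equation}
In $L^2$ these bounds follow from equivariance; for example, $\E|E\T u|^2=n^{-1}\E\norm{\Pi E}_F^2\le N\eta^2\varepsilon^2$. The quantities involving $A$ are $(\ell/\eta)$-Lipschitz. The gradients of the last two are at most $\ell+C\norm E/\sqrt n$, which is at most $C\ell$ in $L^m$ by \eqref{eq:pisier}, since $\E E=0$. Thus \eqref{eq:local} follows from \eqref{eq:pisier}.

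Write $u=u_ie_i+u^\circ$ and $v=v_je_j+v^\circ$. The off-diagonal entries of $\Pi,\Pi'$ have mean zero by sign symmetry, and all entries fluctuate by at most $Cn^{-1/2}$ in $L^m$. Hence, in $L^m$,
\begin{equation}\label{eq:uv}
|1-\pi_0^{-1}u_iv_j|\le Cn^{-1/2},\qquad\norm{u^\circ}_4+\norm{v^\circ}_4\le Cn^{-1/4}.
\end{equation}

Since $\E F^+_{ij}=0$, by \eqref{eq:pisier} it is enough to bound the gradient of
\[
F^+_{ij}=\langle e_ie_j\T-\pi_0^{-1}uv\T,E\rangle+\pi_0^{-1}\langle uv\T,E-\widehat E\rangle .
\]
There are three contributions.

First, differentiating $E$ in the first term gives at most
\[
\ell\,\norm{A'\circ(e_ie_j\T-\pi_0^{-1}uv\T)}_F .
\]
The entry $(i,j)$ is controlled by \eqref{eq:uv}. By H\"older's inequality and $A'^4\le4A^2$, the remaining entries contribute at most
\[
C\ell\bigl(|A\T e_i|^{1/2}\norm{v^\circ}_4+|Ae_j|^{1/2}\norm{u^\circ}_4+\norm A_F^{1/2}\norm{u^\circ}_4\norm{v^\circ}_4\bigr).
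\]
In $L^{32}$ the total is at most $C\ell\varepsilon^{1/2}$.

Second, $E-\widehat E$ is an off-diagonal block of $\eta\sqrt n\,\psi(\mathcal E)$, where
\[
\mathcal E=\frac1{\eta\sqrt n}\begin{bmatrix}0&E\\E\T&0\end{bmatrix}.
\]
In an eigenbasis of $\mathcal E$, the derivative of $\psi(\mathcal E)$ is the entrywise multiplication by the divided differences of $\psi$ \cite[Chapter V]{bhatia}. These lie in $[0,1]$ and vanish when both eigenvalues are in $[-1,1]$. The spectral projection $\mathcal Q$ onto the other eigenvalues satisfies $|\mathcal Qx|\le|\mathcal Ex|$. Differentiating $E-\widehat E$ in the second term therefore gives at most $C\ell(|E\T u|+|Ev|)/(\eta\sqrt n)$, which is at most $C\ell\varepsilon$ in $L^{32}$.

Third, differentiating $u$ and $v$ gives at most $Cn^{-1/2}(|\widehat Ev|+|\widehat E\T u|)$. Since $|\chi(x)|\le|x|$, this is bounded by $Cn^{-1/2}(|Ev|+|E\T u|)$, which is at most $C\eta\varepsilon$ in $L^{32}$.
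\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Set $F^0=F$, $\ell_k=C_1^k\ell$ and $\eta_k=2^{-k}\eta$, and let $F^{k+1}=(F^k)^+$ be formed with the threshold $\eta_k$. Let $\varepsilon_k$ be the quantity in Lemma~\ref{lem:step} at step $k$, and put $\Lambda_k=\ell_k/\eta_k\ge1$ and $x_k=\Lambda_k^4\varepsilon_k$.

Since $(|x|-1/2)_+^2\le C|x|^{32}$, Lemma~\ref{lem:step} gives, as long as $x_k\le1$,
\[
\varepsilon_{k+1}\le C\Lambda_k^{16}\varepsilon_k^8+\Lambda_{k+1}n^{-1/2},\qquad\text{whence}\qquad x_{k+1}\le C_2x_k^8+\Lambda_{k+1}^5n^{-1/2}.
\]
Choose $c_0\le1/2$ with $C_2c_0^6\le1/2$. By hypothesis $x_0\le c_0$ for large $n$. Let $K=\lceil\log_2\log_2n\rceil$. For $k\le K$, the number $\Lambda_k$ is bounded by a power of $\log n$, so $\Lambda_k^5n^{-1/2}\le n^{-1/3}/2$. By induction,
\[
x_k\le\max\bigl(c_0^{2^k},n^{-1/3}\bigr),\qquad k\le K,
\]
and in particular $x_K\le n^{-1/3}$. One more use of Lemma~\ref{lem:step} gives
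\[
\norm{F^{K+1}_{ij}/\eta_{K+1}}_{L^{32}}\le Cx_K^{1/2}\le Cn^{-1/6}.
\]
By Markov's inequality and a union bound, $\norm{F^{K+1}}_\infty\le\eta_{K+1}$ outside an event of probability at most $Cdn^{-16/3}=O(n^{-3})$.

Summing \eqref{eq:split} over the steps, we obtain $F=F_1+\Pi F_2\Pi'$ with
\[
F_1=\sum_{k=0}^K(F^k-E^k)+F^{K+1},\qquad F_2=\pi_0^{-1}\sum_{k=0}^K\widehat E^k .
\]
On the complement of that event, $\norm{F_1}_\infty\le4\eta$ and $\norm{F_2}\le4\pi_0^{-1}\eta\sqrt n$, as required.
\end{proof}

\end{document}
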